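\documentclass[onecolumn,amsmath,amssymb]{revtex4}

\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}

\begin{document}

\title{Whitham Curves as Exact Normal Forms of Hele-Shaw Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the correspondence between Hele-Shaw flow in an air-permeable cell and Whitham theory is exact. In a fixed neighborhood of any singular point, every nearby interface is carried onto a polynomial Whitham curve by an analytic area-preserving map. No symmetry, algebraic ansatz or scaling limit is needed. The Whitham times are $C^1$ coordinates on the space of boundary data. This gives the codimension of every singularity, the singularities of generic families with any number of parameters, and the sharp bound of $k$ bubbles near a $(2,4k+1)$ cusp. Near a $(2,5)$ cusp, every break-off is of Gurevich--Pitaevskii type.
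\end{abstract}

\maketitle

{\it 1. Introduction.} Laplacian growth without surface tension produces singularities even in its stable direction, when air retreats from a viscous liquid. Bubbles form cusps \cite{Howison}, pinch off and disappear. Bettelheim, Agam, Zabrodin and Wiegmann \cite{BAZW}, following \cite{TWZ}, considered a cell that keeps all bubbles at one pressure. They found that a finger close to a $(2,5)$ cusp sheds a bubble according to the Gurevich--Pitaevskii (GP) solution \cite{GP} of the Whitham equations for KdV. Their derivation concerns a mirror-symmetric finger, works to leading order in its slenderness, and starts from a polynomial equation for the interface. Necks were treated in the same spirit in \cite{LBW}.

On the rigorous side, Sakai classified the singular points of a single interface and studied flows that start from them \cite{Sakai}. Entov and Etingof found the limiting shapes of vanishing bubbles and identified the $(2,5)$ cusp as the generic threshold of break-up \cite{EE}. Singularities are absent for generic data \cite{generic}, and a planar flow has at most countably many singular times \cite{FZ}. Regular interfaces depend differentiably on the data \cite{SS}. Recently Collins, Kim and Munoz obtained closing rates and limiting shapes at singular points outside the top stratum \cite{CKM}, which leaves out cusps and necks. We know of no earlier description of all the interfaces that lie close to a cusp or a neck.

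This Letter has two aims. The first is to remove the assumptions and the approximation from the result of \cite{BAZW}, for singularities of every order. The second is to prove a converse: all small values of the Whitham times are realized by perturbing the data, independently at different singular points. Together these say that the Whitham curves are versal unfoldings of Hele-Shaw singularities.

{\it 2. The permeable cell.} The cell is a bounded, smooth, simply connected domain $G$. Air at zero pressure initially fills an open set $A$, and oil is pushed in through $\partial G$. The time integral $u$ of the pressure solves the obstacle problem \cite{EJ}
\begin{equation}\label{obs}
u\ge0,\qquad \Delta u=f\chi_{\{u>0\}}\ \text{ in }G,\qquad u=g\ \text{ on }\partial G .
\end{equation}
For a flat cell $f=\chi_A$. We allow any bounded $f\ge0$ that is positive and real analytic in $A$, which covers curved cells with area element $f\,dx\,dy$. Air occupies $K_g=\{u=0\}$ and oil occupies $\Omega_g=\{u>0\}$.

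Let $\cG\subset C(\partial G)$ be the open set of positive data $g$ with $K_g\subset A$. A {\it flow} is a $C^1$ curve $g(t)$ in $\cG$ whose edge pressure $\dot g$ is positive. The infinite cell of \cite{BAZW} reduces to this setting, as shown at the end of Section 7.

We use the following standard facts \cite{Caf,KN}.

(a) One has $\|u_g-u_{g'}\|_\infty\le\|g-g'\|_\infty$, and $u_{g'}\to u_g$ in $C^1_{\rm loc}$ as $g'\to g$. A compact subset of the interior of $K_g$ lies in $K_{g'}$ for $g'$ near $g$.

(b) A point of $\partial K_g$ is either regular or singular. Near a regular point, $K_g$ is one side of an analytic arc. At a singular point $K_g$ has zero density, and in suitable Cartesian coordinates $z=x+iy$ centered there,
\begin{equation}\label{blow}
\nabla u=f(0)\,(\alpha x,\beta y)+o(|z|),\qquad \alpha+\beta=1,\quad 0\le\alpha\le\beta .
\end{equation}

(c) If $g_j\to g$, any limit of singular points of $u_{g_j}$ is a singular point of $u_g$.

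{\it 3. Whitham curves.} The normal forms are labeled by an {\it order} $m$. There are three series, with $k\ge1$:
\begin{center}
\begin{tabular}{l|c|c|c|c}
 & $m$ & $\kappa$ & indices $I_m$ & $c(m)=|I_m|$\\ \hline
cusp & $4k+1$ & $1$ & $1,3,\dots,m-2$ & $2k$\\
neck & $4k$ & $1$ & $2,4,\dots,m-2$ & $2k-1$\\
dot & $4k-2$ & $-i$ & $0,2,\dots,m-2$ & $2k-1$
\end{tabular}
\end{center}
A dot is an isolated point of air. Take a real polynomial
\begin{equation}\label{R}
R(X)=\kappa^2\,(X^m+a_{m-2}X^{m-2}+\dots+a_0)
\end{equation}
that has a holomorphic square root $\sqrt R\sim\kappa X^{m/2}$ in the upper half-plane. Take a real function $v$ with $dv=-\im(\sqrt R\,dX)$. We call the pair $(R,v)$ a {\it Whitham curve} if on the real axis
\begin{equation}\label{sig}
v\ge0,\qquad \re\sqrt R\ge0,\qquad v\,\re\sqrt R=0 .
\end{equation}
Put $\Lambda=\{X\in\mathbb R: v=0\}$. For dots we also require $\Lambda\subset(-1,1)$. On $\Lambda$ we have $v'=0$ and so $R\ge0$. On the rest of the axis $R\le0$.

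Since $v$ vanishes at both ends of a bounded gap of $\Lambda$, we have $\int_{\rm gap}\sqrt R\,dX=0$. For cusps these are the period conditions that define the algebro-geometric solutions of the KdV Whitham hierarchy \cite{Kri}, and (\ref{sig}) are variational conditions of Lax--Levermore type \cite{LL}. The proofs below use only the definition.

The {\it times} $T=(t_n)_{n\in I_m}$ are the real coefficients in the expansion at infinity
\begin{equation}\label{times}
v=-\im\kappa\Big(\frac{2X^{m/2+1}}{m+2}+\sum_{n\in I_m}t_nX^{n/2}\Big)-\frac{M}{2\pi}\log|X|+o(1).
\end{equation}
The logarithm is present only for dots. For cusps and necks there is no constant term and no multiple of $\arg X$, because $v=0$ on the unbounded parts of $\Lambda$. The times with $n\ge1$ are polynomials in the $a_i$.

The times determine the curve. Indeed, extend $v$ evenly to the lower half-plane, so that $\Delta v=-\lambda$ with $\lambda=2\re\sqrt R\,dX\ge0$ carried by $\Lambda$. Let $\hat v$ have the same times. For cusps and necks, $v-\hat v$ tends to zero at infinity and is subharmonic where it is positive. Hence $v\le\hat v$, and by symmetry $v=\hat v$. For dots, $v-\hat v$ is the logarithmic potential of $\lambda-\hat\lambda$, whose energy is $-\int v\,d\hat\lambda-\int\hat v\,d\lambda\le0$. The logarithmic kernel is strictly positive definite on $(-1,1)$, so $\lambda=\hat\lambda$.

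We may therefore write the air region of a Whitham curve as
\[
\cK(T)=\{(X,Y)\in\mathbb R^2:\ X\in\Lambda,\ Y^2\le R(X)\}.
\]
Its singular points are exactly the multiple roots of $R$ that lie in $\Lambda$. A simple root is a regular tip, and a root of multiplicity at least three is a point of zero density. A double root in $\Lambda$ is an isolated point, since otherwise $\re\sqrt R$ would change sign there.

{\it 4. The exact correspondence.} Fix $g_0\in\cG$. Its singular points are finite in number, and each has an order $m$ from the table. This is Sakai's classification \cite{Sakai}, which we recover in Section 5. Our results concern all data near $g_0$.

\medskip\noindent{\bf Theorem 1 (normal form).} {\it Let $z_0$ be a singular point of order $m$. There is a neighborhood $U$ of $z_0$ with the following property. For every $g$ near $g_0$ there are a Whitham curve of order $m$, with times $T(g)$, and a real analytic embedding $\Psi_g:U\to\mathbb R^2$ with Jacobian $f$, such that
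\[
\Psi_g(K_g\cap U)=\cK(T(g))\cap\Psi_g(U).
\]
Moreover $T(g_0)=0$ and $\Psi_{g_0}(z_0)=0$.}

\medskip\noindent{\bf Theorem 2 (versality).} {\it The times, the polynomial $R$ and the map $\Psi_g$ are $C^1$ functions of $g$. The differentials at $g_0$ of all the times of all the singular points are linearly independent. Along any flow through $g_0$ one has $\dot t_1<0$ at a cusp, $\dot t_2<0$ at a neck and $\dot t_0>0$ at a dot.}

\medskip\noindent{\bf Theorem 3 (generic families).} {\it The data whose singular points have exactly the orders $m_1,\dots,m_l$ form a $C^1$ submanifold of $\cG$ of codimension $\sum c(m_i)$, if there are any such data. For a residual set of $C^1$ families $[0,1]^p\to\cG$, at every parameter value the times of all singular points have independent differentials. In particular
\[
\sum_i c(m_i)\le p .
\]
Conversely, each order with $c(m)\le p$ occurs, in a suitable cell, for a nonempty open set of families.}

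\medskip\noindent{\bf Corollary (number of bubbles).} {\it The set $\cK(T)$ has at most $k$ bounded components for a cusp or a dot, and at most $k-1$ for a neck. At every singular point the bound is attained, with bubbles of positive area, by data arbitrarily close to $g_0$.}
\medskip

Section 9 applies these results to the $(2,5)$ cusp.

{\it 5. The spectral curve of an interface.} We first show that all interfaces near $g_0$ lie on two-sheeted curves over one fixed disc. The variables $\zeta,\eta$ below appear in \cite{LBW}, and their use goes back to Lewy and Stampacchia \cite{LS}. Related conformal reductions to thin obstacle problems appear in \cite{DSV}.

Put $z_0=0$ and use the coordinates of (\ref{blow}). Extend $f$ holomorphically to small complex $(x,y)$, and write $z=x+iy$, $w=x-iy$. Let $Q(z,w)=\frac14\int_0^z\!\int_0^w f$, which is real when $w=\bar z$. For small $z$ and $g$ near $g_0$, the implicit function theorem defines the Schwarz function $S(z)$ by
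\begin{equation}\label{S}
Q_z(z,S)=Q_z(z,\bar z)-\partial_z u(z).
\end{equation}
It is continuous and equals $\bar z$ on $K=K_g$. It is holomorphic in $\Omega=\Omega_g$, because the right side of (\ref{S}) is. Set
\[
\zeta=\frac{z+S}{2},\qquad \eta=\frac{z-S}{2i},
\]
so that $(\zeta,\eta)=(x,y)$ on $K$.

For $g=g_0$, (\ref{blow}) gives $\zeta=\beta z+o(|z|)$ and $\eta=-i\alpha z+o(|z|)$. Choose a small closed disc $B=\{|z|\le r\}$ on which $|\zeta-\beta z|\le|z|/8$. For all $g$ near $g_0$ we then have $|\zeta-\beta z|<r/4$ on $B$. Let $E=\{|\xi|<r/4\}$. Since $\beta\ge\frac12$, the curve $\zeta(\partial B)$ misses $E$ and winds once around it.

{\it (i) Inversion of $\zeta$.} The function $\zeta$ cannot equal a constant from $E$ on a component of $\Omega\cap B$. Such a component would stay away from $\partial B$, and the positive subharmonic function $u$ would vanish on its boundary.

A nonreal $\xi\in E$ has no preimage in $K$. Its preimages are therefore finite in number and have positive local degrees, which add up to one. So there is exactly one, and it is simple. Since nonconstant holomorphic maps are open, real values in $E$ are also taken at most once in $\Omega\cap B$. Thus $\zeta$ has a holomorphic inverse $z(\xi)$ on $E\setminus\Lambda$, where
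\[
\Lambda=E\setminus\zeta(\Omega\cap B)\subset\mathbb R .
\]
As $\xi$ tends to a point of $\Lambda$, all cluster points of $z(\xi)$ lie in $K$.

{\it (ii) Reflection.} Put $F(x,y)=\int_0^yf(x,y')\,dy'$, which is injective in $y$ near the origin of $\mathbb C^2$. Regard $\eta$ as a function of $\xi$, and define
\[
\omega(\xi)=F(\xi,\eta(\xi)),\qquad
\sigma=\frac{\omega(\xi)+\overline{\omega(\bar\xi)}}2,\qquad
\delta=\frac{\omega(\xi)-\overline{\omega(\bar\xi)}}2,\qquad D=\delta^2 .
\]
These functions are bounded uniformly in $g$. At real points outside $\Lambda$, $\sigma$ is real and $\delta$ is imaginary. At points of $\Lambda$, $\im\omega\to0$ by (i). Hence $\im\sigma$ and $\im D$ tend to zero at every point of the real diameter. By the reflection principle, $\sigma$ and $D$ are holomorphic in all of $E$ and real on the diameter. There $D\ge0$ on $\Lambda$ and $D\le0$ off $\Lambda$.

{\it (iii) The air region.} We claim that
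\begin{equation}\label{air}
K\cap B\cap\{|x|<r/4\}=\{z\in B:\ x\in\Lambda,\ (F(x,y)-\sigma(x))^2\le D(x)\},
\end{equation}
and that $\delta(x+i0)\ge0$ on $\Lambda$.

Since $\delta^2$ is holomorphic, $\delta$ and $z(\xi)$ extend continuously to the diameter from each side. Points with nonreal $\zeta$ are dense in $\Omega\cap\zeta^{-1}(E)$. So a point of $\partial K\cap B$ with abscissa $x$ is one of $z(x\pm i0)$. Both ends of the vertical chord of $B$ over $x$ lie in $\Omega$, because $\zeta(\partial B)$ misses $E$.

If $x\notin\Lambda$, the chord therefore misses $K$. If $x\in\Lambda$, the points $z(x\pm i0)$ lie in $K$ and have $F=\sigma(x)\pm\delta(x+i0)$. When $D(x)=0$ they coincide, and the chord meets $K$ in that point alone.

When $D(x)>0$, the upper branch of $z(\xi)$ continues holomorphically across the axis near $x$, with $\re z=\xi$ for real $\xi$. It is thus locally conformal, and maps the upper side of the axis to the upper side of a graph over $x$. The lower branch stays near the different point $z(x-i0)$. So there is no oil just below $z(x+i0)$. The chord then meets $K$ in the whole segment between the two points, with $z(x+i0)$ on top. This proves the claim.

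{\it (iv) The potential.} The holomorphic form $F\,dx-2iQ_z(z,w)\,dz$ on $\mathbb C^2$ is closed, since $dw\wedge dz=2i\,dx\wedge dy$. Write it as $dH$ with $H(0)=0$. For complex $(x,y)$ put $N=Q(z,\bar z)+\im H(x,y)$, where $\bar z$ is the complex conjugate of $z=x+iy$. Then
\[
dN=\im(F\,dx)+2\re\big[(Q_z(z,\bar z)-Q_z(z,w))\,dz\big].
\]
At real points $w=\bar z$ and $dN=F\,d\im x$. Hence $N=0$ on $\mathbb R^2$, and $N=O(|\im y|^2)$ for real $x$. By (\ref{S}), the function $W(x,y)=u(z)-N(x,y)$ satisfies
\begin{equation}\label{dW}
dW=-\im(F\,dx)\quad\text{at every point of $\mathbb C^2$ where } w=S(z).
\end{equation}

Put $V(\xi)=W(\xi,\eta(\xi))$ and $v(\xi)=\frac12[V(\xi)+V(\bar\xi)]$. These functions extend continuously to $E$ by zero on $\Lambda$, and
\[
dV=-\im(\omega\,d\xi),\qquad dv=-\im(\delta\,d\xi).
\]
At real $\xi\notin\Lambda$ we have $|\im\eta|\le C|\im\omega|=C|v'|$. Since $u(z(\xi))>0$, it follows that
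\begin{equation}\label{pos}
v(\xi)>-C\,v'(\xi)^2\qquad(\xi\in\mathbb R\setminus\Lambda).
\end{equation}
In particular $v$ is positive at its critical points in the gaps.

{\it (v) The order.} Take $g=g_0$. Then $0\in\Lambda$ and $\delta=-if(0)(\alpha/\beta)\xi+o(|\xi|)$. If $D\not\equiv0$, then (\ref{air}) shows that the singular point is isolated. If $D\equiv0$, then $v\equiv0$. By (\ref{pos}) the whole diameter lies in $\Lambda$, so $K$ is locally an analytic arc.

The points of this second kind form a compact one-dimensional manifold. If it were nonempty it would contain a Jordan curve. Then $u$ would vanish inside the curve by the maximum principle, and $K$ would not be an arc there. Hence the singular points are finite in number, and at each of them $D=b\,\xi^m+\dots$ with $b\ne0$ and $m\ge2$. This defines the order.

A side of the origin on which $D>0$ lies in $\Lambda$, and $\delta(\xi+i0)>0$ there. On a side where $D<0$ we have $v>0$. For $m=2$ this follows from the formula for $\delta$. For $m\ge3$ it follows from (\ref{pos}), because $|v|\asymp|\xi|^{m/2+1}$ while $v'^2\asymp|\xi|^m$. There are now three cases.

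If $m$ is odd, a rotation by $\pi$ makes $b>0$. Positivity of $v$ on the left means $\sin\pi(m/2+1)<0$, so $m=4k+1$. If $m$ is even and $b>0$, positivity of $\delta$ on both sides gives $m=4k$. If $m$ is even and $b<0$, positivity of $v$ on both sides gives $m=4k-2$. In all cases $\delta=\kappa|b|^{1/2}\xi^{m/2}(1+O(\xi))$ for $\im\xi>0$.

The complex curve $(F-\sigma)^2=D$ is the closure of the graph $w=S(z)$ over $\Omega$ together with its complex conjugate. Equation (\ref{S}) reads $\int_S^{\bar z}f\,dw=4\partial_zu$, so this curve does not depend on the origin or the axes. Its Milnor number at a zero of $D$ is the multiplicity of that zero minus one. The order is therefore intrinsic. For $g$ near $g_0$, the order of a singular point near $0$ is the multiplicity of the corresponding zero of $D$.

{\it 6. Reduction to a polynomial.} We now prove Theorem 1. For nonreal $\xi$, the unique preimage $z(\xi)$ is continuous in $g$. The uniform bounds on $\omega$ then show that $\sigma$, $D$ and $v$ are continuous in $g$, locally uniformly in $E$.

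For $g=g_0$ the function
\[
\varphi_0(\xi)=\Big[\frac{m+2}{2\kappa}\int_0^\xi\delta\,d\xi\Big]^{2/(m+2)}
\]
is a real analytic coordinate with $\varphi_0'(0)>0$. In the coordinate $X=\varphi_0(\xi)$ we have $D\,d\xi^2=\kappa^2X^m\,dX^2$. For $g$ near $g_0$ we get $D\,d\xi^2=\tilde D(X)\,dX^2$, with $\tilde D$ close to $\kappa^2X^m$ on a fixed disc $|X|\le2\rho$.

The next step is the versal deformation of a zero of a quadratic differential \cite{HM}, a relative of the area-preserving versality theorem \cite{iso}. We include its short proof. Let $\mathcal A$ be the Banach algebra of real series $\sum c_nX^n$ with norm $\sum|c_n|\rho^n$. For real series $\psi$ with $\psi'\in\mathcal A$, and $R$ as in (\ref{R}), consider the polynomial map
\[
(\psi,a_0,\dots,a_{m-2})\mapsto R(\psi)\,\psi'^2\in\mathcal A .
\]
Its derivative at $\psi=X$, $a=0$ sends the variation $X^n$ of $\psi$ to $\kappa^2(m+2n)X^{m+n-1}$, for $n\ge0$. It sends the unit variation of $a_i$ to $\kappa^2X^i$. This is an isomorphism. The inverse function theorem gives $\psi$ and $a$, analytic in $\tilde D$, with $\tilde D=R(\psi)\psi'^2$. The map $\psi$ is univalent because $\psi'$ is close to $1$. With $\varphi=\psi\circ\varphi_0$ we obtain
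\begin{equation}\label{nf}
D=R(\varphi)\,\varphi'^2 .
\end{equation}

It remains to verify (\ref{sig}). Let $J=\varphi_0^{-1}[-\rho/2,\rho/2]$. At each end of $J$, either $D>0$, or else $D<0$, $v>0$ and $v$ increases outward. This holds for $g_0$ by (v), and persists for nearby $g$. Suppose that $v\le0$ at a point of $J\setminus\Lambda$. Then $v$ has a nonpositive minimum at an interior point of $J$ outside $\Lambda$, contrary to (\ref{pos}). So $v>0$ on $J\setminus\Lambda$. Together with (ii) and (iii), this gives (\ref{sig}) on $\varphi(J)$ for
\[
\sqrt R=(\delta/\varphi')\circ\varphi^{-1},\qquad \tilde v=v\circ\varphi^{-1}.
\]

All roots of $R$ are near $0$, where this branch of $\sqrt R$ is holomorphic above the axis. So $\sqrt R$ and $\tilde v$ continue to the upper half-plane, and $\sqrt R\sim\kappa X^{m/2}$ by continuity in $g$. Beyond each end of $\varphi(J)$ there are no roots. There either $\sqrt R$ stays positive and $\tilde v$ stays zero, or $\sqrt R$ stays imaginary and $\tilde v$ keeps increasing. Thus $(R,\tilde v)$ is a Whitham curve.

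On a small fixed neighborhood $U$ of the origin put
\begin{equation}\label{Psi}
\Psi_g(x,y)=\Big(\varphi(x),\ \frac{F(x,y)-\sigma(x)}{\varphi'(x)}\Big).
\end{equation}
This map is injective and has Jacobian $F_y=f$. By (\ref{air}) and (\ref{nf}) it carries $K_g\cap U$ onto $\cK(T(g))\cap\Psi_g(U)$. For $g_0$ we have $R=\kappa^2X^m$ and $\tilde v(0)=0$, so $T(g_0)=0$. Theorem 1 is proved.

{\it 7. The times as coordinates.} We prove Theorem 2 in four steps. A dot over a symbol denotes the derivative in a direction $\dot g\in C(\partial G)$.

{\it (i) Variation of $u$.} Let $h=h[\dot g]$ be the bounded harmonic function in $\Omega_g$ that equals $\dot g$ on $\partial G$ and zero at the regular points of $\partial K_g$. It is unique because the remaining boundary points are finite in number. We claim that $\dot u=h$.

Let $g_j,g_j'\to g$ with $\epsilon_j=\|g_j-g'_j\|>0$, and put
\[
q_j=(u_{g_j}-u_{g_j'})/\epsilon_j,\qquad h_j=h[(g_j-g_j')/\epsilon_j].
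\]
We have $|q_j|\le1$ by (a), and $q_j\Delta q_j\ge0$ by (\ref{obs}). Caccioppoli's inequality bounds $q_j$ in $H^1_{\rm loc}(G)$. For large $j$, $q_j$ is harmonic on any given compact subset of $\Omega_g$, and zero on any given compact subset of the interior of $K_g$. Every subsequential limit is therefore harmonic in $\Omega_g$, with zero trace on the regular arcs. The same holds for limits of $h_j$, since $|h_j|\le h[1]$.

In a fixed collar of $\partial G$, the functions $q_j-h_j$ are harmonic, uniformly bounded, and zero on $\partial G$. So each of their limits is a bounded harmonic function with zero boundary values off a finite set, and it vanishes. Thus $q_j-h_j\to0$ locally in $\Omega_g$, with all derivatives. This is strict differentiability at every $g$. Hence $u_g$ is a $C^1$ function of $g$ on compact subsets of the oil.

{\it (ii) Variation of the curve.} For nonreal $\xi$, the simple root $z(\xi)$ is now $C^1$ in $g$, and so are $\omega(\xi)$ and $V(\xi)$. By (\ref{dW}), the variation of $\eta$ at fixed $\xi$ does not contribute to $\dot V$. Therefore
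\begin{equation}\label{Vdot}
\dot V(\xi)=h(z(\xi)).
\end{equation}
This function is harmonic in each half of $E$ and is bounded by $\|\dot g\|$. On a circle $|\xi|=r'<r/4$ the gradient estimate gives
\[
|\dot\omega|+|\dot\sigma|+|\dot D|\le C\|\dot g\|/|\im\xi| .
\]
On the same circle $|\xi^2-r'^2|=2r'|\im\xi|$. Apply Cauchy's formula to $(\xi^2-r'^2)D$ and $(\xi^2-r'^2)\sigma$. The integrands are $C^1$ in $g$ at all but two points of the circle, with uniformly bounded derivatives. By dominated convergence, $D$ and $\sigma$ are $C^1$ in $g$ in the supremum norm on smaller discs.

By Section 6, the same holds for $\varphi$, $R$, $\Psi_g$ and the times with $n\ge1$. For $t_0$, fix a small nonreal $\xi_*$. The difference $v(\xi_*)-t_0$ is an analytic function of $a$ and $\varphi(\xi_*)$, given by the convergent series (\ref{times}). So $t_0$ is $C^1$ as well.

{\it (iii) The differentials of the times.} Differentiate $v=\tilde v\circ\varphi$ at $g_0$, for $\im\xi>0$ and $X=\varphi_0(\xi)$. The variation of $\varphi$ contributes $O(|X|^{m/2})$. The variation of $\sqrt R$ is the finite sum $\frac\kappa2\sum\dot a_iX^{i-m/2}$. So the variation of $\tilde v$ consists of the terms with $\dot t_n$, a logarithm, and finitely many negative powers of $X$. By (\ref{Vdot}) the total is bounded as $X\to0$, so the logarithm and the negative powers are absent. We obtain
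\begin{equation}\label{jet}
\frac{h(z(\xi))+h(z(\bar\xi))}{2}=-\im\kappa\sum_{n\in I_m}\dot t_nX^{n/2}+O(|X|^{m/2}).
\end{equation}
Thus the rates of change of the times are the leading coefficients of the even part of the pressure.

Near a cusp, $X^{1/2}$ maps the oil conformally onto a half-disc and takes the interface to the diameter. Near a neck, $X$ does the same for each of the two sides. Near a dot, $X$ is an ordinary local coordinate, and $h$ extends harmonically to the dot. Every component of $\Omega_{g_0}$ reaches $\partial G$, by the maximum principle, so $\Omega_{g_0}$ is connected. If $\dot g>0$, then $h>0$. Hopf's lemma in these coordinates gives $\dot t_1<0$ at a cusp and $\dot t_2<0$ at a neck. At a dot, $\dot t_0=h(z_0)>0$.

{\it (iv) Independence.} Add the dots to $\mathbb C\setminus K_{g_0}$ and attach the interface, counting each neck twice. The coordinates just described make this a connected, noncompact, bordered Riemann surface. Its Schottky double is an open Riemann surface. On such a surface a holomorphic function can have any prescribed finite jets at finitely many points \cite{Forster}. If the border is empty we use a polynomial on $\mathbb C$ instead.

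Given any real numbers $\tau_n$ at each singular point, prescribe there
\[
\Theta=\kappa\sum_{n\in I_m}\tau_nX^{n/2}+O(|X|^{m/2}).
\]
Use the opposite sign on the lower side of a neck, and the conjugate jet at the mirror image of a dot. These conditions are invariant under $\Theta\mapsto\overline{\Theta\circ\iota}$, where $\iota$ is the involution of the double. After averaging we may assume that $\Theta$ is real on the border.

Then $h=-\im\Theta$ equals $h[\dot g]$ for $\dot g=h|_{\partial G}$. By (\ref{jet}), $\dot t_n=\tau_n$ at every singular point. This proves Theorem 2.

{\it The infinite cell.} Suppose that $u=\nu t\log|z|+O(1)$ at infinity, with $\nu>0$. Let $G=\{|z|<L\}$, and let the closure of $A$ lie in a smaller disc $|z|<L'$, outside which $f=0$. The boundary value of $u$ satisfies
\[
g=\mathcal E(u_g)+\nu t\log(L/L').
\]
Here $\mathcal E$ is the bounded harmonic extension outward from $|z|=L'$, evaluated on $\partial G$. By (i), the map $g\mapsto\mathcal E(u_g)$ is $C^1$. Its derivative is a positive operator, of norm less than one as long as the air has positive area. The implicit function theorem shows that $g(t)$ is $C^1$ with $\dot g>0$. It is thus a flow in our sense.

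{\it 8. Generic families and the number of bubbles.} Let $Z$ be the set of data with the same list of orders $m_1,\dots,m_l$ as $g_0$. Let $T$ collect the times of all its singular points. By (c) and Section 5(v), the singular points of any $g$ near $g_0$ are roots of the polynomials $R_1,\dots,R_l$, and their orders are the multiplicities.

If $g\in Z$, these $l$ points use up all $\sum m_i$ roots. Each $R_i$ then has a single root, which lies in $\Lambda$ and equals $0$ by (\ref{R}). Hence $T(g)=0$. Conversely, $T(g)=0$ implies $g\in Z$ by the uniqueness proved in Section 3. So $Z=\{T=0\}$ near $g_0$, and Theorem 2 makes it a $C^1$ submanifold of codimension $\sum c(m_i)$.

The times have independent differentials in a family exactly when the family is transverse to $Z$. Since $Z$ is only known to be $C^1$, we apply Thom's argument in charts. By separability, $Z$ is covered by countably many closed balls, each inside a $C^1$ chart that has $T$ among its coordinates. The families transverse to $Z$ within one such ball form an open set.

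This set is also dense. Near the parameters mapped into the ball, approximate the $T$-component of the family in $C^1$ by a smooth map. Subtract a small regular value, which exists by Sard's theorem. Then glue with a cut-off, keeping the other coordinates fixed. There are countably many lists of orders, so the families transverse to every $Z$ form a residual set.

A transverse intersection at an interior parameter value survives perturbation. To finish Theorem 3 we therefore need only one example of each order. Local examples are classical \cite{KN,Sch}. Here are examples with compact air and $f=1$. For dots, take $u=|z|^2/4$ if $k=1$, and $u=y^2/2+\re z^{2k}$ if $k\ge2$, in a small disc.

For a cusp take $D=\epsilon^2\xi^m(1-\xi)$ and $\Lambda=[0,1]$. For a neck take $D=\epsilon^2\xi^m(1-\xi^2)$ and $\Lambda=[-1,1]$. Let $\delta=\sqrt D$ be holomorphic off $\Lambda$ and nonnegative on its upper side. Let $v=-\im\int\delta\,d\xi$ vanish on $\Lambda$. For small $\epsilon$, the argument principle shows that $z=\xi+i\delta$ maps $\{|\xi|<2\}\setminus\Lambda$ conformally onto an outer neighborhood of $K=\{x\in\Lambda,\ y^2\le D(x)\}$. Write $\xi=\xi_1+i\xi_2$ and $v_j=\partial v/\partial\xi_j$, and put
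\[
u=v-\xi_2v_2+\tfrac12(\xi_2^2+v_1^2).
\]
Since $x=\xi_1+v_1$ and $y=\xi_2-v_2$, we get $du=v_1dx+\xi_2dy$. Thus $x-u_x+iu_y=\xi$ is holomorphic in $z$, which gives $\Delta u=1$. Both $u$ and $\nabla u$ vanish on $\partial K$, so $u>0$ just outside the regular arcs. Near the origin $|v_{22}|\le\frac12$, and Taylor's formula gives $u\ge v(\xi_1)+\xi_2^2/4>0$ off $\Lambda$. A thin neighborhood of $K$ serves as the cell. Theorem 3 is proved.

For the Corollary we count roots of $R$. A bounded component of $\Lambda$ uses at least two, and the end of an unbounded component uses at least one. A bounded gap uses at least two more, at the maximum of $v$. With $n\ge1$ bounded components this requires $4n+1$ roots for a cusp, $4n+4$ for a neck and $4n-2$ for a dot. The bounds follow.

For sharpness choose distinct real $x_i$, and take $v$ proportional to
\[
-\im X^{3/2}\prod_{i=1}^{k}(X-x_i)^2,\qquad
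-\im (X^2-1)^{3/2}\prod_{i=1}^{k-1}(X-x_i)^2,\qquad
\re\prod_{i=1}^{k}(X-x_i)^2 .
\]
Here $x_i<0$ for the cusp and $|x_i|<1$ for the neck. These functions satisfy (\ref{sig}). After a translation and a scaling they are Whitham curves with arbitrarily small times. By Theorem 2 they are realized by data $g$ close to $g_0$. Each $x_i$ is then a dot of order two. Replacing $g$ by $g-\epsilon$ makes the time $t_0$ of each of these dots negative, and each opens into a bubble of positive area.

{\it 9. The $(2,5)$ finger and bubble break-off.} For $m=5$ the times are $(t_1,t_3)$, normalized as in \cite{BAZW}. We first list the Whitham curves. The hodograph relation and the constants below are those of \cite{GP,BAZW}. What we need in addition is that no other curve is possible.

If $\Lambda$ has no bounded component of positive length, then $R$ has just one root $e$ of odd multiplicity. Expansion (\ref{times}) gives
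\[
\sqrt R=(X-e)^{1/2}P_1(X),\qquad v=-\tfrac27\im\big[(X-e)^{3/2}P_2(X)\big],
\]
\[
P_1=X^2+\tfrac12eX+\tfrac38e^2+\tfrac32t_3,\qquad
P_2=X^2+\tfrac32eX+\tfrac{15}8e^2+\tfrac72t_3,
\]
together with
\begin{equation}\label{hod}
\tfrac58e^3+\tfrac32et_3+t_1=0 .
\end{equation}
Conditions (\ref{sig}) say that $P_1\ge0$ for $X\ge e$ and $P_2\ge0$ for $X\le e$. They reduce to $5e^2+24t_3\ge0$ when $e\le0$, and to $3e^2+8t_3\ge0$ when $e\ge0$. The curve is singular exactly when equality holds.

On the admissible range of $e$, (\ref{hod}) makes $t_1$ a decreasing function of $e$. For $t_3\ge0$ it takes every value. For $t_3<0$ it omits exactly the interval
\begin{equation}\label{zone}
t_C<t_1<t_A,\qquad t_A=\sqrt{54/5}\,|t_3|^{3/2},\qquad t_C=-\sqrt{2/27}\,|t_3|^{3/2}.
\end{equation}
At $t_1=t_A$ we have $R=(X-e)(X+e/4)^4$ with $e=-(24|t_3|/5)^{1/2}$. This is a neck of order four, which cuts off the area $2\int_e^{-e/4}\sqrt R\,dX=\frac{25\sqrt5}{84}|e|^{7/2}$. At $t_1=t_C$ there is a dot of order two at $X=-3e/4$.

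By uniqueness, these are the only Whitham curves outside the zone (\ref{zone}). Inside it, $\Lambda$ must have a bounded component of positive length. The root count of Section 8 then forces
\begin{equation}\label{gp}
R=(X-e_1)(X-e_2)(X-e_3)(X-d)^2,\qquad e_1<e_2<d<e_3,\qquad\int_{e_2}^{e_3}\sqrt R\,dX=0 .
\end{equation}
This is the GP curve. It describes a regular finger and one regular bubble.

\medskip\noindent{\bf Theorem 4.} {\it Let a flow $g_0(t)$ have a $(2,5)$ cusp at $z_0$ at $t=0$, and put $\gamma=-\dot t_1(0)>0$. There are a neighborhood $U$ of $z_0$ and a time interval $I$ around $0$ such that the following holds for every flow $C^1$-close to $g_0(t)$ on $I$. The time $t_1$ vanishes exactly once in $I$. Let $\mu$ be the value of $-t_3$ at that moment.

If $\mu<0$, the interface stays regular in $U$. If $\mu=0$, its only singularity in $U$ is one instantaneous $(2,5)$ cusp. If $\mu>0$, there are exactly two singular events in $U$: a bubble breaks off through a neck of order four, and later vanishes at a dot of order two. Between these events the interface is an exact area-preserving image of the GP curve (\ref{gp}). As the flow tends to $g_0(t)$, the initial area and the lifetime of the bubble are}
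\[
\frac{25\sqrt5}{84}\Big(\frac{24\mu}5\Big)^{7/4}\big(1+O(\mu^{1/2})\big),\qquad
\Big(\sqrt{\frac{54}5}+\sqrt{\frac2{27}}\Big)\frac{\mu^{3/2}}{\gamma}\,\big(1+o(1)\big).
\]

{\it Proof.} By Theorem 2, on a short interval all nearby flows have $\dot t_1\le-\gamma/2$ and bounded $\dot t_3$. Each one traces a graph $t_3=\theta(t_1)$ of bounded slope, over an interval containing a fixed neighborhood of $0$, with $\theta(0)=-\mu$.

Extend $t_A$ and $t_C$ by zero to $t_3\ge0$. They are then $C^1$ functions of $t_3$ with zero derivative at $0$. If $I$ is short, both $t_1-t_A(\theta(t_1))$ and $t_1-t_C(\theta(t_1))$ have slope at least $\frac12$, and each vanishes once.

If $\mu\le0$, both zeros are at $t_1=0$. The graph then misses the closure of the zone (\ref{zone}), except that it passes through $T=0$ when $\mu=0$. If $\mu>0$, the graph enters the zone once, through $t_A$, and leaves it once, through $t_C$. Both crossings have $t_1=O(\mu^{3/2})$, and hence $t_3=-\mu(1+O(\mu^{1/2}))$. The statements now follow from Theorem 1, because $\Psi_g$ preserves area. $\square$

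{\it 10. Discussion.} The GP curves found in \cite{BAZW} as the leading approximation to a symmetric finger describe every interface near a $(2,5)$ cusp exactly, up to the map (\ref{Psi}). The asymmetry of the finger, the curvature of the cell and the distant parts of the bubble affect only this map and two numbers. Area-preserving maps are natural here because both the bubble areas and the equal-pressure conditions are periods of $Y\,dX$. We do not assert that the higher times are constant along a physical flow. They are $C^1$ functions of physical time, and Theorem 4 shows that the drift of $t_3$ is negligible on the scale of the break-off.

Theorem 3 orders all singularities by the number of parameters needed to see them, with physical time counted as one. One parameter gives the orders $2$ and $4$. A second parameter adds only the $(2,5)$ cusp, unfolded by the GP solution. Three parameters add the orders $6$ and $8$. Four add the $(2,9)$ cusp, near which two detached bubbles can coexist.

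\begin{thebibliography}{99}

\bibitem{Howison} S. D. Howison, SIAM J. Appl. Math. {\bf 46}, 20 (1986).

\bibitem{BAZW} E. Bettelheim, O. Agam, A. Zabrodin and P. Wiegmann, Phys. Rev. Lett. {\bf 95}, 244504 (2005); arXiv:nlin/0505027.

\bibitem{TWZ} R. Teodorescu, P. Wiegmann and A. Zabrodin, Phys. Rev. Lett. {\bf 95}, 044502 (2005).

\bibitem{GP} A. V. Gurevich and L. P. Pitaevskii, Sov. Phys. JETP {\bf 38}, 291 (1974).

\bibitem{LBW} S.-Y. Lee, E. Bettelheim and P. Wiegmann, Physica D {\bf 219}, 22 (2006); arXiv:nlin/0604054.

\bibitem{Sakai} M. Sakai, Acta Math. {\bf 166}, 263 (1991); Ann. Scuola Norm. Sup. Pisa {\bf 20}, 323 (1993); {\it Small Modifications of Quadrature Domains}, Mem. Amer. Math. Soc. {\bf 206} (2010).

\bibitem{EE} V. Entov and P. Etingof, {\it On the breakup of air bubbles in Hele-Shaw cell}, arXiv:0805.0020.

\bibitem{generic} R. Monneau, J. Geom. Anal. {\bf 13}, 359 (2003); A. Figalli, X. Ros-Oton and J. Serra, Publ. Math. IH\'ES {\bf 132}, 181 (2020).

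\bibitem{FZ} F. Franceschini and W. Zato\'n, {\it $C^\infty$ partial regularity of the singular set in the obstacle problem}, arXiv:2102.00923.

\bibitem{SS} S. Serfaty and J. Serra, Anal. PDE {\bf 11}, 1803 (2018).

\bibitem{CKM} C. Collins, I. Kim and S. Munoz, {\it Space-time geometry of Hele-Shaw flow}, arXiv:2608.16509.

\bibitem{EJ} C. M. Elliott and V. Janovsk\'y, Proc. Roy. Soc. Edinburgh A {\bf 88}, 93 (1981); B. Gustafsson, SIAM J. Math. Anal. {\bf 16}, 279 (1985).

\bibitem{Caf} L. A. Caffarelli, Acta Math. {\bf 139}, 155 (1977); J. Fourier Anal. Appl. {\bf 4}, 383 (1998). For variable $f$ see also \cite{generic} and Section 2 of \cite{FZ}.

\bibitem{KN} D. Kinderlehrer and L. Nirenberg, Ann. Scuola Norm. Sup. Pisa {\bf 4}, 373 (1977).

\bibitem{Kri} I. M. Krichever, Funct. Anal. Appl. {\bf 22}, 200 (1988); G. V. Potemin, Russian Math. Surveys {\bf 43}(5), 252 (1988).

\bibitem{LL} P. D. Lax and C. D. Levermore, Comm. Pure Appl. Math. {\bf 36}, 253 (1983).

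\bibitem{LS} H. Lewy and G. Stampacchia, Comm. Pure Appl. Math. {\bf 22}, 153 (1969).

\bibitem{DSV} G. De Philippis, L. Spolaor and B. Velichkov, arXiv:2110.14075; L. Ferreri, L. Spolaor and B. Velichkov, arXiv:2604.23843.

\bibitem{HM} J. Hubbard and H. Masur, Acta Math. {\bf 142}, 221 (1979); V. P. Kostov, Funct. Anal. Appl. {\bf 18}, 335 (1984).

\bibitem{iso} Y. Colin de Verdi\`ere, Duke Math. J. {\bf 116}, 263 (2003); M. D. Garay, Topology {\bf 43}, 1081 (2004).

\bibitem{Forster} O. Forster, {\it Lectures on Riemann Surfaces} (Springer, 1981), \S26.

\bibitem{Sch} D. G. Schaeffer, Ann. Scuola Norm. Sup. Pisa {\bf 4}, 133 (1977).

\end{thebibliography}
\end{document}
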